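\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theorem}[lem]{Theorem}
\newtheorem{corollary}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[lem]{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cW}{\mathcal W}
\newcommand{\pl}{\preccurlyeq}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Quantum Ergodic Restriction in Codimension Two]{Quantum Ergodic Restriction in Codimension Two:\\ Vertical Geodesics of the Picard Manifold}
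\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X=\mathrm{PGL}_2(\mathbb Z[i])\backslash\mathbb H^3$, and let $\{u_j\}$ be an orthonormal basis of Hecke--Maass cusp forms on $X$. For $z\in\CC$ and $\psi\in C_c^\infty(0,\infty)$, put
\[
 \mu_j(\psi,z)=\int_0^\infty\psi(y)|u_j(z,y)|^2\,\frac{dy}y,\qquad
 M(\psi)=\frac1{\vol(X)}\int_0^\infty\psi(y)\,\frac{dy}y .
\]
We prove an asymptotic formula for $\mu_j(\psi,z)$ for almost all $j$, with a power saving that is uniform in $z$. It shows that a density-one subsequence equidistributes along the geodesic above $z$ if and only if $z\notin\mathbb Q(i)$. For $z\in\mathbb Q(i)$, the ratio $\mu_j(\psi,z)/M(\psi)$ has a limiting distribution with no atom in $(0,\infty)$, so every equidistributing subsequence has density zero. All results are unconditional.
\end{abstract}
\maketitle

\section{Introduction}

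The quantum ergodic restriction problem asks whether almost all Laplace eigenfunctions of a manifold with ergodic geodesic flow have equidistributed mass along a given submanifold. For hypersurfaces satisfying an asymmetry condition, this was proved by Toth and Zelditch \cite{TZ} and by Dyatlov and Zworski \cite{DZ}. In codimension two, the trajectories that meet the submanifold form a null set, and ergodicity says nothing about them. The first case is the following.

\begin{question}\label{q}
Given a geodesic in a hyperbolic three-manifold of finite volume, is there a density-one subsequence of eigenfunctions whose mass equidistributes along it?
\end{question}

To our knowledge, no geodesic was previously known to have this property, and earlier work concerns upper bounds. On a compact three-manifold, an eigenfunction of frequency $t$ has mass $O(t)$ on a geodesic segment \cite{BGT,CS}, while equidistribution requires a bounded mass. For Hecke--Maass forms, Hou \cite{Hou} has studied restrictions to surfaces and to tubes around geodesics.

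More is known on the modular surface, where geodesics are hypersurfaces. Young \cite{Y1} conjectured equidistribution along the imaginary axis, and Sun and Zhang \cite{SZ} proved it with a power saving for almost all even forms in short spectral intervals. For Eisenstein series, Young \cite{Y2} proved equidistribution on generic vertical geodesics and showed that it fails on rational ones. He predicted a similar failure for cusp forms.

We answer Question~\ref{q} for every geodesic that runs into the cusp of the Picard manifold. Let $F=\mathbb Q(i)$, $\OO=\mathbb Z[i]$, $\Gamma=\mathrm{PGL}_2(\OO)$ and $X=\Gamma\backslash\mathbb H^3$, where $\mathbb H^3=\{(z,y):z\in\CC,\ y>0\}$. Let $\{u_j\}$ be an orthonormal basis of Hecke--Maass cusp forms on $X$, with Laplace eigenvalues $1+t_j^2$. Writing $e[w]=e^{2\pi i\Re w}$, we have (see \cite{EGM})
\begin{equation}\label{eq:fourier}
 u_j(z,y)=\rho_j\,y\sum_{0\ne n\in\OO}\lambda_j(n)K_{it_j}(2\pi|n|y)e[nz].
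\end{equation}
The Hecke eigenvalue $\lambda_j(n)$ is real and depends only on the ideal $(n)$. We write $t_j\sim T$ for $T<t_j\le2T$. By the Weyl law there are $\asymp T^3$ such forms. Put $\ell_j=L(1,\sym^2u_j)/\zeta_F(2)$ and
\[
 \mu_j(\psi,z)=\int_0^\infty\psi(y)|u_j(z,y)|^2\,\frac{dy}y,\qquad
 M(\psi;s)=\frac1{\vol(X)}\int_0^\infty\psi(y)\frac{\sin(s/y)}{s/y}\,\frac{dy}y .
\]
The mass predicted by equidistribution is $M(\psi)=M(\psi;0)$. Let $\|w\|$ be the distance from $w$ to $\OO$, and for $t_j\sim T$ define
\begin{equation}\label{eq:E}
 E_j(\psi,z)=\frac1{4\ell_j}\sum_{\substack{a,b\in\OO,\ a\ne b\\ |a|=|b|\le T^{1/4}}}
 \frac{\lambda_j(ab)}{|a|^2}\,M\Bigl(\psi;\frac{t_j\|(a-b)z\|}{|a|}\Bigr).
\end{equation}

\begin{theorem}\label{thm:main}
There is an absolute constant $\delta>0$ such that, for $\psi\in C_c^\infty(0,\infty)$ and $T\ge2$,
\[
 \sum_{t_j\sim T}\bigl|\mu_j(\psi,z)-M(\psi)-E_j(\psi,z)\bigr|\ll_\psi T^{3-\delta},
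\]
uniformly in $z\in\CC$.
\end{theorem}

The exponent $\delta$ is small, and we have not computed it. The pair $(a,b)$ in \eqref{eq:E} corresponds to the rotation by $a/b$ about the geodesic. This rotation commensurates $\Gamma$ exactly when $z\in F$, which explains the following dichotomy.

\begin{corollary}\label{cor}
\textup{(i)} If $z\notin F$, then $\sum_{t_j\sim T}|\mu_j(\psi,z)-M(\psi)|=o(T^3)$. Hence there is a density-one subsequence along which $\mu_j(\psi,z)\to M(\psi)$ for every $\psi$. If $\|nz\|\gg|n|^{-B}$ for some $B\ge1$ and all $0\ne n\in\OO$, the saving is a power of $T$.

\textup{(ii)} Let $z\in F$ have denominator $q$, and let $M(\psi)\ne0$. Then the distribution of $\mu_j(\psi,z)/M(\psi)$ over $t_j\sim T$ converges to a probability measure $\nu_q$ on $[0,\infty)$ that depends only on $q$. Its mean is the number of units congruent to $1$ modulo $q$, and it has no atom in $(0,\infty)$. In particular, every subsequence along which $\mu_j(\psi,z)\to M(\psi)$ has density zero.
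\end{corollary}

\begin{proof}
The function $s\mapsto M(\psi;s)$ is Schwartz, so $M(\psi;ts)$ and $t\partial_tM(\psi;ts)$ are bounded. By Lemma~\ref{lem:orth}, inequality \eqref{eq:sob} and the divisor bound, the terms of \eqref{eq:E} with $|a|>K$ contribute $O(T^3K^{-1/2})$ to $\sum_{t_j\sim T}|E_j|$. If $z\notin F$ and $K$ is fixed, the other terms contribute $o(T^3)$, because $\|(a-b)z\|>0$. Under the Diophantine condition they are $O(T^{-1})$ even for $K=T^{1/(2B+2)}$. The usual diagonal argument gives the subsequence. This proves (i).

If $z$ has denominator $q$, then $\|(a-b)z\|$ vanishes when $a\equiv b\pmod q$ and is at least $1/|q|$ otherwise. Thus $E_j=M(\psi)G_j/\ell_j+O(T^{-1})$, with $G_j$ as in \eqref{eq:G}. Now (ii) follows from Lemma~\ref{lem:law}. Taking $\psi\ge0$ shows that $\nu_q$ is supported on $[0,\infty)$.
\end{proof}

For $|q|>2$, no nontrivial element of $\Gamma$ fixes the geodesic pointwise. The failure in (ii) is then caused by the Hecke correspondences alone.

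\medskip
\noindent{\bf Outline of the proof of Theorem~\ref{thm:main}.}
After inserting \eqref{eq:fourier}, only pairs of frequencies of nearly equal modulus interact. The Hecke relation then leads to sums of the shape
\[
 T^{-2}\sum_{\substack{|a|\asymp T\\ |a|-|b|=O(1)}}\lambda_j(ab)e[(a-b)z],
\]
with weights depending on $t_j$. On the modular surface, the corresponding reduction is carried out in \cite{SZ}, and the spectral large sieve finishes the proof. Here the sum has $T^3$ terms, its indices have norm $T^4$, and there are only $T^3$ forms. The large sieve bounds the second moment of the inner sum by $T^{7+\eps}$, and we need $T^{7-c}$.

Following an idea of Qi \cite{Q1,Q2}, we enlarge the spherical spectrum to a family of representations of $\mathrm{PGL}_2(\CC)$. We take a family of size $T^4/Q$, where $Q$ is a small power of $T$. The Kuznetsov formula and Poisson summation lead to pairs $(A,B)$ in a translate of $\OO^2$ with $AB\approx ab$ and $|A|\approx|B|$. We show that all but $T^{3-c}$ solutions come from rational rotations of $(a,b)$. These resonant solutions could contribute $T^7$. However, the weights involve $|a/b|^{i\tau}$ only for $|\tau|<t_j$. This forces $AB-ab$ away from zero and confines its argument, which gives the required saving.

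\medskip
\noindent{\bf Organisation of the paper.}
Section~\ref{sec:prelim} collects the spectral tools, and Section~\ref{sec:bessel} evaluates the Bessel integral. Section~\ref{sec:count} solves the counting problem. Section~\ref{sec:sparse} proves the second moment estimate, and Section~\ref{sec:proof} deduces Theorem~\ref{thm:main}. Appendix~\ref{app} constructs the measure $\nu_q$.

\section{Preliminaries}\label{sec:prelim}

We assume that $T$ is large, and call a quantity negligible if it is $O_k(T^{-k})$ for every $k$. Implied constants may depend on $\psi$, $\eps$ and fixed exponents, but not on $z$. Arguments of Hecke eigenvalues are nonzero elements of $\OO$. We fix a smooth even function $\chi:\mathbb R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$.

Put $\omega_j=|\rho_j|^2t_j/\sinh(\pi t_j)$. The mean value of $\lambda_j(n)^2$ over $\OO$ is $\ell_j$, and $\int_0^\infty K_{it}(x)^2x\,dx=\pi t/(2\sinh\pi t)$. The Rankin--Selberg method therefore gives
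\begin{equation}\label{eq:RS}
 \omega_j\ell_j=4/\vol(X).
\end{equation}
We use the bounds $\omega_j\ll t_j^\eps$ \cite[Proposition~3.1]{Ko} and $\lambda_j(n)\ll|n|^{1/4}$ \cite{BB}, and the Hecke relation
\begin{equation}\label{eq:hecke}
 \lambda_j(m)\lambda_j(n)=\frac14\sum_{d\in\OO,\ d\mid(m,n)}\lambda_j(mn/d^2).
\end{equation}

\subsection{The spectral large sieve}

The cuspidal representations $\pi$ of $\Gamma\backslash\mathrm{PGL}_2(\CC)$ have parameters $(t_\pi,p_\pi)\in\mathbb R\times\mathbb Z$, up to sign. The form $u_j$ generates a representation with parameter $(t_j,0)$. By \cite[Theorem~1]{Q1}, for $K,P,Y\ge1$,
\[
 \sum_{|t_\pi|\le K,\ |p_\pi|\le P}\frac1{L(1,\sym^2\pi)}\Bigl|\sum_{|m|\le Y}b_m\lambda_\pi(m)\Bigr|^2
 \ll(K^2+P^2)\Bigl(KP+\frac{Y^2}{KP}\Bigr)(KPY)^\eps\sum_m|b_m|^2 .
\]
The choice $K=2T$, $P=1+Y/T$ gives the following.

\begin{lem}\label{lem:sieve}
For $1\le Y\ll T^2$,
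\[
 \sum_{t_j\sim T}\omega_j\Bigl|\sum_{|m|\le Y}b_m\lambda_j(m)\Bigr|^2\ll T^{2+\eps}(T+Y)\sum_m|b_m|^2 .
\]
\end{lem}

\subsection{The Kuznetsov formula}

Let $h(t,p)$ be even, entire in $t$, and rapidly decreasing in both variables, uniformly on horizontal strips. The formula of Bruggeman and Motohashi \cite[Theorem~10.1]{BM}, in the form given in \cite[\S3]{Q1}, is
\begin{multline}\label{eq:kuz}
 \sum_\pi\frac{\lambda_\pi(m)\lambda_\pi(n)}{L(1,\sym^2\pi)}h(t_\pi,p_\pi)
 +\frac1\pi\sum_p\int_{\mathbb R}\frac{\tau_{it,p}(m)\tau_{it,p}(n)}{|\zeta(1+2it,2p)|^2}h(2t,4p)\,dt\\
 =\frac{\delta_{(m),(n)}}{16\pi^3}f(0)
 +\frac1{64\pi^3}\sum_{u\in\{1,i\}}\sum_{c\ne0}\frac{S(m,un;c)}{|c|^2}\cH\Bigl(\frac{2\pi\sqrt{umn}}c\Bigr).
\end{multline}
Here $\tau_{it,p}$ is real and bounded by the divisor function, and $\zeta(s,p)$ is a Hecke zeta function with $\zeta(s,0)=\zeta_F(s)$. The Kloosterman sum is $S(m,n;c)=\sum_{xx'\equiv1\,(c)}e[(mx+nx')/c]$. With $\varrho=\varrho_1+i\varrho_2$,
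\begin{equation}\label{eq:H}
 f(\varrho)=\sum_p\int_{\mathbb R}h(t,p)(t^2+p^2)e^{2i(t\varrho_1+p\varrho_2)}dt,\qquad
 \cH(w)=2\int_{\CC/2\pi i\mathbb Z}f(\varrho)e^{2i\Re(w\cosh\varrho)}d\varrho .
\end{equation}
This expression for $\cH$ is derived from \cite[Theorem~12.1]{BM} in \cite[\S4]{Q1}. The derivation is written there for a Gaussian, but uses only the rapid decay of $h$. Here and below, integrals over complex variables are taken with respect to area.

Let $Z=T^\eta$ with $0<\eta\le1/10$ fixed. For $t_0\asymp T$, $\Delta=T/Z^2$ and $1\le P\le\Delta$, we take
\begin{equation}\label{eq:h}
 h(t,p)=\bigl(e^{-(t-t_0)^2/\Delta^2}+e^{-(t+t_0)^2/\Delta^2}\bigr)e^{-p^2/P^2}.
\end{equation}
Then $f\ll T^3P$, and $f$ has negligible mass outside the region
\begin{equation}\label{eq:suppf}
 |\varrho_1|\le Z/\Delta,\qquad \operatorname{dist}(\varrho_2,\pi\mathbb Z)\le Z/P .
\end{equation}

\begin{lem}\label{lem:small}
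If $|w|\le TP/Z^2$, then $\cH(w)\ll_k|w|^2T^{-k}$ for every $k$. The same holds, with $P=1$, if $e^{-p^2/P^2}$ is replaced by $\mathbf 1_{p=0}$.
\end{lem}

\begin{proof}
We have $f=-\frac14\nabla^2g$, where
\[
 g(\varrho)=2\sqrt\pi\,\Delta e^{-\Delta^2\varrho_1^2}\cos(2t_0\varrho_1)\sum_pe^{-p^2/P^2+2ip\varrho_2}.
\]
The phase in \eqref{eq:H} is harmonic, so
\[
 \cH(w)=2|w|^2\int g(\varrho)|\sinh\varrho|^2e^{2i\Re(w\cosh\varrho)}d\varrho .
\]
We may restrict smoothly to the region \eqref{eq:suppf}, enlarged by a factor $2$, where $\sinh\varrho\ll Z/P$. There the first $\varrho_1$-derivative of $\Re(w\cosh\varrho)$ is $O(T/Z)$, and the higher ones are $O(T^2/Z^2)$. Each integration by parts against $\cos(2t_0\varrho_1)$ therefore saves a factor $Z$. In the second case the sum over $p$ is replaced by $1$, and the proof is the same.
\end{proof}

By Weil's bound $S(m,n;c)\ll|(m,n,c)||c|^{1+\eps}$, the factor $|w|^2$ makes the sum over the corresponding moduli $c$ converge.

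\begin{lem}\label{lem:orth}
There is a constant $c_0>0$ such that, uniformly in the coefficients $b_{\mathfrak m}$ indexed by ideals,
\[
 \sum_{t_j\sim T}\omega_j\Bigl|\sum_{N\mathfrak m\le T}b_{\mathfrak m}\lambda_j(\mathfrak m)\Bigr|^2=(c_0+o(1))T^3\sum_{\mathfrak m}|b_{\mathfrak m}|^2 .
\]
\end{lem}

\begin{proof}
Use \eqref{eq:kuz} with the second test function of Lemma~\ref{lem:small}, with $Z=T^{1/10}$ and $T/2\le t_0\le3T$. The Kloosterman terms are negligible. The Eisenstein term is $O(\Delta T^{1+\eps}\sum|b_{\mathfrak m}|^2)$, while $f(0)\sim2\sqrt\pi\Delta t_0^2$. Integrating over $t_0\in[T\mp T^{9/10},2T\pm T^{9/10}]$ gives matching upper and lower bounds.
\end{proof}

In particular, $\sum_{t_j\sim T}\omega_j\ll T^3$. To handle coefficients that depend on $t_j$, we use Gallagher's inequality $|F_j(t_j)|\le|J|^{-1}\int_J|F_j|+\int_J|F_j'|$, for an interval $J\subset(T,2T]$ containing $t_j$. With Cauchy's inequality it gives
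\begin{equation}\label{eq:sob}
 \sum_{t_j\in J}\omega_j|F_j(t_j)|\ll T^{3/2}\sup_{t\in J}\Bigl(\sum_{t_j\in J}\omega_j\bigl(|F_j(t)|^2+T^2|F_j'(t)|^2\bigr)\Bigr)^{1/2}.
\end{equation}

\subsection{The diagonal term}

\begin{lem}\label{lem:ell}
We have
\[
 \sum_{t_j\sim T}\omega_j\Bigl|\ell_j-\frac14\sum_{|a|\le T^{1/4}}\frac{\lambda_j(a^2)}{|a|^2}\Bigr|^2\ll T^{5/2+\eps}.
\]
\end{lem}

\begin{proof}
Since $\frac14\sum_a\lambda_j(a^2)|a|^{-2s}=L(s,\sym^2u_j)/\zeta_F(2s)$, a contour shift gives
\[
 \frac14\sum_a\frac{\lambda_j(a^2)}{|a|^2}\chi\Bigl(\frac{|a|}T\Bigr)=\ell_j
 +O_k\Bigl(\frac1T\int_{\mathbb R}\frac{|L(\frac12+iv,\sym^2u_j)|}{(1+|v|)^k}\,dv\Bigr).
\]
By \cite[Theorem~3.3]{BCCFL}, $\sum_{t_j\sim T}|L(\frac12+iv,\sym^2u_j)|^2\ll(1+|v|)^{O(1)}T^{4+\eps}$. The error term thus contributes $O(T^{2+\eps})$. By Lemma~\ref{lem:sieve}, a dyadic range $|a|\asymp N$ with $T^{1/4}\le N\ll T$ contributes $O(T^{2+\eps}(T+N^2)N^{-2})$.
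\end{proof}

\section{The Bessel integral}\label{sec:bessel}

Let $R=T^\delta$, where $0<\delta<1/100$ is fixed, and put $\phi(x)=1-\chi(Rx/T)$. Let $u_j^\sharp$ be the series \eqref{eq:fourier} with the extra factor $\phi(|n|)$, and let $\mu_j^\sharp$ be its mass against $\psi$ on the geodesic above $z$. Then
\begin{equation}\label{eq:sharp}
 \mu_j^\sharp=\omega_j\sum_{m,n}\lambda_j(m)\lambda_j(n)e[(m-n)z]\phi(|m|)\phi(|n|)\cB_{t_j}(|m|,|n|),
\end{equation}
where
\[
 \cB_t(x_1,x_2)=\frac{\sinh\pi t}t\int_0^\infty\psi(y)K_{it}(2\pi x_1y)K_{it}(2\pi x_2y)\,y\,dy .
\]

\subsection{Removal of the low frequencies}

\begin{lem}\label{lem:low}
We have $\sum_{t_j\sim T}|\mu_j(\psi,z)-\mu_j^\sharp|\ll T^3/R$.
\end{lem}

\begin{proof}
Let $k(P,P')$ be the indicator function of $d(P,P')\le1/(2T)$, normalised to have integral $1$. Its Selberg transform is at least $1/2$ on $[0,2T]$. Let $\nu$ be a complex measure on a fixed compact subset of $\mathbb H^3$, and put $G(P)=\sum_{\gamma\in\Gamma}\int k(\gamma P,P')\,d\nu(P')$. Bessel's inequality gives
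\[
 \sum_{t_j\sim T}|\nu(u_j)|^2\ll\|G\|_1\|G\|_\infty\ll T^3\|\nu\|\sup_P|\nu|\bigl(B(P,1/T)\bigr).
\]
For $y\in\operatorname{supp}\psi$, a point mass yields $\sum_{t_j\sim T}|u_j(z,y)|^2\ll T^3$. The difference $u_j-u_j^\sharp$ is the convolution of $u_j(\cdot,y)$ on $\CC/\OO$ with $\sum_{n\in\OO}\chi(R|n|/T)e[n\,\cdot]$. This kernel has $L^1$-norm $O(1)$ and supremum $O(T^2/R^2)$. Hence $\sum_{t_j\sim T}|(u_j-u_j^\sharp)(z,y)|^2\ll T^3/R^2$, and Cauchy's inequality completes the proof.
\end{proof}

\subsection{A uniform approximation}

For $T\le t\le2T$ and $r=\sqrt{x_1x_2}$, define
\begin{equation}\label{eq:W}
 \cW_t(x_1,x_2)=\frac{\phi(r)^2}{16\pi tr^2}\int_{-t}^t\psi\Bigl(\frac{\sqrt{t^2-\tau^2}}{2\pi r}\Bigr)\Bigl(\frac{x_1}{x_2}\Bigr)^{i\tau}d\tau .
\end{equation}
On the support of the integrand,
\begin{equation}\label{eq:gap}
 T/R\le r\ll T,\qquad t-|\tau|\asymp r^2/T\ge T/R^2 .
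\end{equation}
Each derivative of the factor $\psi(\cdot)$ in $t$ or $\tau$ costs $O(T/r^2)$. In particular,
\begin{equation}\label{eq:Wbound}
 \cW_t\ll T^{-2},\qquad T\partial_t\cW_t\ll R^2T^{-2}.
\end{equation}

\begin{lem}\label{lem:model}
Let $x_1,x_2\ge1$. If $|x_1-x_2|>R^2$, then $\phi(x_1)\phi(x_2)\cB_t(x_1,x_2)$ and $\cW_t(x_1,x_2)$ are both negligible. Otherwise they differ by $O(R^{10}T^{-4})$.
\end{lem}

A truncation of $\cB_t$ of this kind is proved in \cite[\S3]{SZ} from the Bessel equation. We use a product formula, which also yields the main term.

\begin{proof}
The formula of Dixon and Ferrar (see \cite[Chapter~5, Problems]{Le}) reads
\[
 \sinh(\pi t)K_{it}(x)K_{it}(x')=\frac\pi2\int_{|\log(x/x')|}^\infty J_0\bigl(\sqrt{2xx'\cosh\xi-x^2-x'^2}\bigr)\sin(t\xi)\,d\xi .
\]
It follows from $2K_{it}(x)K_{it}(x')=\int_{\mathbb R}e^{it\xi}K_0(\sqrt{x^2+x'^2+2xx'\cosh\xi})\,d\xi$ by shifting the contour to $\Im\xi=\pm\pi$ and subtracting. Hence
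\begin{equation}\label{eq:Bs}
 \cB_t(x_1,x_2)=\frac\pi{2t}\int_0^\infty\Psi(s)\xi'(s)\sin(t\xi(s))\,ds,\qquad
 \Psi(s)=\int_0^\infty\psi(y)J_0(2\pi y\sqrt s)\,y\,dy,
\end{equation}
where $2x_1x_2\cosh\xi(s)=s+x_1^2+x_2^2$, so that
\[
 \xi'(s)=\bigl(s+(x_1-x_2)^2\bigr)^{-1/2}\bigl(s+(x_1+x_2)^2\bigr)^{-1/2}.
\]
The function $2\pi\Psi(|w|^2)$ is the Fourier transform of $\psi(|w|)$ on $\CC$, and $\psi$ vanishes near $0$. Thus $\Psi$ decays rapidly, and $\int_0^\infty s^k\Psi(s)\,ds=0$ for all $k\ge0$. Taylor expansion of $\xi'\sin(t\xi)$ at $s=0$ now gives, for $|x_1-x_2|\ge1$,
\[
 \cB_t(x_1,x_2)\ll_k\Bigl(\frac t{|x_1^2-x_2^2|}+\frac1{(x_1-x_2)^2}\Bigr)^k .
\]
Integration by parts in \eqref{eq:W} gives $\cW_t\ll_k(1+r^2|\log(x_1/x_2)|/T)^{-k}$. These bounds prove the first assertion.

Now let $x=|x_1-x_2|\le R^2$. We may assume $r\ge T/(2R)$. The substitution $v=2r\sinh(\xi/2)$ turns \eqref{eq:Bs} into
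\begin{align*}
 \cB_t(x_1,x_2)&=\frac\pi{2t}\int_x^\infty\Psi(v^2-x^2)\frac{\sin(2t\operatorname{arsinh}(v/2r))}{\sqrt{r^2+v^2/4}}\,dv\\
 &=\frac\pi{2tr}\int_x^\infty\Psi(v^2-x^2)\sin(tv/r)\,dv+O(R^{10}T^{-4}).
\end{align*}
Take the classical Laplace transform
\[
 \int_x^\infty e^{-wv}J_0\bigl(\beta\sqrt{v^2-x^2}\bigr)dv=\frac{e^{-x\sqrt{w^2+\beta^2}}}{\sqrt{w^2+\beta^2}}\qquad(\Re w>0)
\]
with $\beta=2\pi y$, integrate against $\psi(y)y\,dy$, and let $w\to\mp it/r$. After the substitution $\tau^2=t^2-(2\pi ry)^2$, the main term becomes
\[
 \frac1{16\pi tr^2}\int_{-t}^t\psi\Bigl(\frac{\sqrt{t^2-\tau^2}}{2\pi r}\Bigr)e^{i\tau(x_1-x_2)/r}d\tau .
\]
Finally, $(x_1-x_2)/r=\log(x_1/x_2)+O(R^9T^{-3})$ and $\phi(x_1)\phi(x_2)=\phi(r)^2+O(R^6T^{-2})$. In the second estimate, the terms linear in $\log(x_1/x_2)$ cancel.
\end{proof}

When $x_1=x_2=r$, we have $\cW_t(r,r)=\phi(r)^2t^{-2}\Omega(r/t)$, where
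\[
 \Omega(x)=\frac1{16\pi x^2}\int_{-1}^1\psi\Bigl(\frac{\sqrt{1-\tau^2}}{2\pi x}\Bigr)d\tau
 =\frac\pi2\int_0^{1/(2\pi x)}\frac{\psi(y)\,y\,dy}{\sqrt{1-4\pi^2x^2y^2}} .
\]
These two expressions show that $\Omega(|w|)\in C_c^\infty(\CC)$. The second one also gives, for real $s$,
\begin{equation}\label{eq:Omega}
 \int_\CC\Omega(|w|)e[sw]\,dw=\frac14\int_0^\infty\psi(y)\frac{\sin(s/y)}{s/y}\,\frac{dy}y=\frac{\vol(X)}4M(\psi;s).
\end{equation}

\section{A counting problem}\label{sec:count}

Let $H\ge2$, put $D=T^{1/26}$, and let $\Lambda$ be any translate of $\OO^2$ in $\CC^2$. We consider the solutions $(a,b)\in\OO^2$, $(A,B)\in\Lambda$ of
\begin{equation}\label{eq:system}
 T/H\le|a|,|b|\le TH,\qquad \bigl||a|-|b|\bigr|\le H,\qquad\bigl||A|-|B|\bigr|\le H,\qquad|AB-ab|\le H .
\end{equation}
Let $\Theta$ be the set of fractions $\theta=\gamma/\gamma'$ with $\gamma,\gamma'\in\OO$ coprime and $|\gamma|=|\gamma'|\le D$. Here $\gamma'$ is necessarily an associate of $\bar\gamma$. We call a solution \emph{resonant} if, possibly after interchanging $a$ and $b$,
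\begin{equation}\label{eq:res}
 A=\theta a+x,\qquad B=\bar\theta b+y
\end{equation}
with $\theta\in\Theta$ and $|x|,|y|<1/(2D)$.

In any representation \eqref{eq:res}, the pair $(x,y)$ lies in a fixed translate of $\gamma'^{-1}\OO\times\gamma^{-1}\OO$. For a resonant solution, $(x,y)$ is therefore determined by $\theta$. So are the classes of $a$ modulo $\gamma'$ and of $b$ modulo $\gamma$.

\begin{lem}\label{lem:count}
The number of nonresonant solutions of \eqref{eq:system} is $O(H^CT^{3+\eps}/D)$, where $C$ is absolute. The estimate is uniform in $\Lambda$.
\end{lem}

\begin{proof}
In this proof, $\lesssim$ means $\ll H^CT^\eps$ with an absolute $C$. We may assume $H\le T^{1/10}$, since the claim is trivial otherwise. Put
\[
 v_1=a+\bar b,\quad v_2=-i(a-\bar b),\qquad w_1=A+\bar B,\quad w_2=-i(A-\bar B).
\]
Then $v_1,v_2\in\OO$, and $w_1,w_2$ lie in fixed translates of $\OO$. We have
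\[
 |v_{1}|^2,\ |v_2|^2=|a|^2+|b|^2\pm2\Re(ab),\qquad v_2\bar v_1=2\Im(ab)-i(|a|^2-|b|^2),
\]
and $|a|^2+|b|^2=2|ab|+O(H^2)$. The same holds for $w_1,w_2$ and $A,B$. Therefore
\begin{equation}\label{eq:gram}
 |v_l|^2-|w_l|^2\ll H^2\ \ (l=1,2),\qquad \Re(v_2\bar v_1-w_2\bar w_1)\ll H,\qquad \Im(v_2\bar v_1),\ \Im(w_2\bar w_1)\ll TH^2 .
\end{equation}
By symmetry we may assume $|v_1|\ge|v_2|$, so that $|v_1|\ge T/H$.

\smallskip
\noindent\emph{Step 1: a short linear relation.}
By the divisor bound, each $w_1$ admits $\lesssim1$ values of $v_1$. There are thus $\lesssim T^2$ pairs $(v_1,w_1)$. Fix one of them. By \eqref{eq:gram}, the point $(v_2,w_2)$ is at distance $\lesssim1$ from the segment $\{s(v_1,w_1):-1\le s\le1\}$. It has $\lesssim T$ possible values, and either coordinate determines the other up to $\lesssim1$ choices.

Cover these points by $\lesssim T/D$ sets of diameter at most $D$. If no set contains two points that differ in both coordinates, there are $\lesssim T/D$ points, which is acceptable. Otherwise, subtraction in \eqref{eq:gram} gives $d,d'\in\OO$ with
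\[
 0<|d|,|d'|\le D,\qquad \Re(\bar dv_1)-\Re(\bar d'w_1)\ll H .
\]
Write $\bar dv_1=k+i\xi$ and $\bar d'w_1=k'+i\xi'$. The first number lies in $\OO$, and the second lies in a translate of $\OO$ determined by $d'$. We have
\begin{equation}\label{eq:conic}
 k-k'\ll H,\qquad|d'|^2(k^2+\xi^2)-|d|^2(k'^2+\xi'^2)\ll H^2D^4 ,
\end{equation}
and all four coordinates are $\lesssim TD$. From now on we may discard any $\lesssim T^2/D$ pairs $(v_1,w_1)$.

\smallskip
\noindent\emph{Step 2: the case $|d|\ne|d'|$.}
There are $\lesssim TD^5$ choices of $(d,d',k,k')$. For each of them, $(\xi,\xi')$ lies within $O(HD^2)$ of a fixed conic. It therefore lies in one of $\lesssim TD^{-6}$ squares of side $D^7$. The squares that contain only one solution of \eqref{eq:conic} account for $\lesssim T^2/D$ pairs.

In the remaining case there is a second solution $(\xi+u,\xi'+u')$, with $0\ne(u,u')\in\mathbb Z^2$ and $|u|,|u'|\le D^7$. Then
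\[
 |d'|^2(2u\xi+u^2)-|d|^2(2u'\xi'+u'^2)\ll H^2D^4 .
\]
Given $(d,d',u,u')$, this leaves $\lesssim TD^5$ choices of $(\xi,\xi')$. Next fix $k-k'$, in $O(H)$ ways. The second condition in \eqref{eq:conic} is now quadratic in $k$, with leading coefficient $|d'|^2-|d|^2\in\mathbb Z\setminus\{0\}$. It has $\lesssim D^2$ solutions. Altogether we obtain $\lesssim D^4\cdot D^{14}\cdot TD^5\cdot D^2=T^2/D$ pairs.

\smallskip
\noindent\emph{Step 3: the case $|d|=|d'|$.}
For each $d'$, the condition $|\xi'|\le T/D^3$ holds for $\lesssim T^2/D^3$ values of $w_1$. We discard these. Since $|\xi^2-\xi'^2|\lesssim TD$, the remaining pairs satisfy $|\xi\mp\xi'|\lesssim D^4$ for one choice of sign. Thus $w_1$ is at distance $\lesssim D^4$ from $\theta v_1$ or $\theta\bar v_1$, for some $\theta\in\Theta$. Since $(v_2,w_2)$ is close to a real multiple of $(v_1,w_1)$, the same relation holds between $w_2$ and $v_2$.

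Conjugating $v_1$ and $v_2$ amounts to interchanging $a$ and $b$. We conclude that \eqref{eq:res} holds with $|x|,|y|\lesssim D^4$. There are $\lesssim D^{22}$ such triples $(\theta,x,y)$, and
\[
 |\theta ay+\bar\theta bx+xy|=|AB-ab|\le H .
\]
If the solution is nonresonant, then $|y|\ge1/(2D)$, say. For each $b$, the number $a$ then lies in a disc of radius $2HD$. This gives $\lesssim T^2D^{24}\le T^3/D$ solutions.
\end{proof}

\section{Beyond the large sieve for sparse coefficients}\label{sec:sparse}

Let $Q=T^\kappa$ and $Z=T^\eta$. We fix $0<\kappa<1/10$ so small that the bound in Lemma~\ref{lem:count} is $O(T^3/Q)$ when $H=Q^3$. We write $F\pl G$ for $|F|\ll Z^CG$, with $C$ absolute. The fixed exponent $\eta>0$ is assumed so small that each of the finitely many powers $Z^C$ below is at most $Q^{1/2}$.

Let $T\le t_0\le2T$, and let $V(x,\tau)$ be a smooth function such that
\begin{equation}\label{eq:V}
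 \operatorname{supp}V\subset\{T/Z\le x\le TZ,\ |\tau|\le t_0-T/Z\},\qquad
 x^kT^l\partial_x^k\partial_\tau^lV\ll_{k,l}Z^{k+l}.
\end{equation}
Put
\[
 w(a,b)=\frac1T\int_{\mathbb R}V\bigl(\sqrt{|ab|},\tau\bigr)|a/b|^{i\tau}d\tau .
\]

\begin{theorem}\label{thm:sparse}
Uniformly in $\alpha,\beta\in\CC$,
\[
 \sum_{|t_j-t_0|\le T/Z^2}\omega_j\Bigl|\sum_{a,b}w(a,b)e[\alpha a+\beta b]\lambda_j(ab)\Bigr|^2\pl T^7Q^{-1/2}.
\]
\end{theorem}

\subsection{Transformation of the second moment}

We use the coordinates $a=\zeta e^\sigma$, $b=\zeta e^{-\sigma}$, with $\sigma=\sigma_1+i\sigma_2\in\CC/2\pi i\mathbb Z$. Then
\[
 w(a,b)=W(|\zeta|,\sigma_1),\qquad W(x,\sigma_1)=\frac1T\int V(x,\tau)e^{2i\tau\sigma_1}d\tau\ll_k(1+T|\sigma_1|/Z)^{-k}.
\]
At a negligible cost we multiply $w$ by $\chi(\sigma_1)$, so that $w\in C_c^\infty(\CC^2)$. On $\OO^2$ it is negligible outside the set
\[
 \cA=\bigl\{(a,b)\in\OO^2:T/Z\le\sqrt{|ab|}\le TZ,\ \bigl||a|-|b|\bigr|\le Z^4\bigr\},\qquad\#\cA\pl T^3 .
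\]

We apply \eqref{eq:kuz} with the test function \eqref{eq:h} and $P=T/Q$. By positivity, the spectral side majorises a constant multiple of the sum in Theorem~\ref{thm:sparse}. By the divisor bound, the diagonal term is $\pl T^3P\cdot T^3=T^7/Q$. By Lemma~\ref{lem:small}, the moduli $|c|>Z^5Q$ are negligible. The set $\cA$ is stable under $(a,b)\mapsto(ia,b)$, which absorbs the unit $u$. It therefore suffices to prove
\begin{equation}\label{eq:goal}
 \sum_{0<|c|\le Z^5Q}\frac1{|c|^2}\sum_{(a,b)\in\cA}|\Sigma(ab,c)|\pl T^7Q^{-1/2},
\end{equation}
where
\[
 \Sigma(n,c)=\sum_{a,b}w(a,b)e[\alpha a+\beta b]S(ab,n;c)\cH\bigl(2\pi\sqrt{abn}/c\bigr).
\]

Open the Kloosterman sum, and apply Poisson summation to $a$ and $b$ modulo $c$. For $(x,c)=1$, the complete sum $\sum_{a,b\,(c)}e[(xab+a^*a+b^*b)/c]$ has modulus $|c|^2$. There are at most $|c|^2$ classes $x$, and the Poisson factor is $|c|^{-4}$. With $\Lambda=\OO^2-c(\alpha,\beta)$, we obtain
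\begin{equation}\label{eq:poisson}
 |\Sigma(n,c)|\le\sum_{(A,B)\in\Lambda}|\cI(A,B)|,\qquad
 \cI(A,B)=\int_{\CC^2}w(a,b)\cH\Bigl(\frac{2\pi\sqrt{abn}}c\Bigr)e\Bigl[-\frac{Aa+Bb}c\Bigr]da\,db .
\end{equation}
Each derivative of $w\cH$ in $a$ or $b$ costs $\pl T/|c|$. We may thus assume $|A|,|B|\pl T$.

\subsection{The dual integral}

\begin{lem}\label{lem:dual}
Let $T/Z\le\sqrt{|n|}\le TZ$, $1\le|c|\le Z^5Q$ and $|A|,|B|\pl T$. Put $L=1+\bigl||A|-|B|\bigr|$. Then $\cI(A,B)$ is negligible unless
\begin{gather}
 |AB-n|\pl|c|^2\pl1+|AB-n|,\label{eq:c1}\\
 L\pl Q,\qquad\Im(AB/n)\pl LQT^{-2}.\label{eq:c2}
\end{gather}
In all cases, $\cI(A,B)\pl T^4|c|/Q$.
\end{lem}

\begin{proof}
Fix $\nu=\sqrt n$, and put
\[
 \Xi=Ae^\sigma+Be^{-\sigma},\qquad\Phi=2\nu\cosh\varrho-\Xi,\qquad U=2\nu\sinh\varrho,\qquad U'=Ae^\sigma-Be^{-\sigma}.
\]
By \eqref{eq:H},
\begin{equation}\label{eq:I}
 \cI(A,B)=4\iiint f(\varrho)\chi(\sigma_1)W(|\zeta|,\sigma_1)|\zeta|^2e[\zeta\Phi/c]\,d\zeta\,d\sigma\,d\varrho ,
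\end{equation}
and we may insert the factor $\chi(\varrho_1)$. Put $\eps_0=Z^4|c|/T$. Since $4AB=\Xi^2-U'^2$ and $4n=(2\nu\cosh\varrho)^2-U^2$, we have
\begin{equation}\label{eq:id}
 4(AB-n)=U^2-U'^2+O(Z^5|c|)\qquad\text{whenever }|\Phi|\le\eps_0 .
\end{equation}

\smallskip
\noindent\emph{Step 1: the size of $AB-n$.}
Replace $f$ and $W$ in \eqref{eq:I} by their definitions, and fix the frequencies $t,p,\tau$. Up to a negligible error, $\bigl||t|-t_0\bigr|\le T/(2Z)$ and $|p|\le T$. By \eqref{eq:V},
\begin{equation}\label{eq:sep}
 |t|-|\tau|\ge T/(2Z).
\end{equation}
For fixed $\zeta$, the gradients of the phase in $\varrho$ and in $\sigma$ have lengths $2|G_1|$ and $2|G_2|$, where
\[
 G_1=\pi\zeta U/c+t-ip,\qquad G_2=\pi\zeta U'/c-\tau .
\]
All higher derivatives of the phase in these variables are $O(Y)$, where $Y=Z^{C_0}T^2/|c|$ and $C_0$ is absolute. Put $K=T/Z^2+ZY^{1/2}$. Where $|G_1|\ge K$ or $|G_2|\ge K$, each integration by parts saves a factor $(1+Y/K)/K\ll Z^{-2}$. We may therefore insert $\chi(|G_1|/K)\chi(|G_2|/K)$ at a negligible cost.

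On the support of this factor, $\zeta U/c$ and $\zeta U'/c$ are $O(T+K)=O(Z^2K)$. Each $\zeta$-derivative of the amplitude now costs $O(Z^3/T)$, so the $\zeta$-integral is negligible unless $|\Phi|\le\eps_0$. Thus $\cI(A,B)$ is negligible unless there is a point at which \eqref{eq:id} holds and $|G_1|,|G_2|\le2K$.

At such a point $U,U'\pl|c|$, which gives the first bound in \eqref{eq:c1}. The second is trivial if $|c|\le Z^{C_0+10}$. For larger $c$ we have $K\le2T/Z^2$, and \eqref{eq:sep} gives
\[
 |U|-|U'|\ge\frac{|c|}{\pi|\zeta|}\bigl(|t|-|\tau|-4K\bigr)\gg|c|Z^{-2}.
\]
By \eqref{eq:id}, it follows that $|AB-n|\gg|c|^2Z^{-4}$. From now on we assume \eqref{eq:c1}.

\smallskip
\noindent\emph{Step 2: the argument of $AB/n$.}
Return to \eqref{eq:I}. The symmetry $(\zeta,\sigma,\varrho)\mapsto(-\zeta,\sigma+\pi i,\varrho+\pi i)$ lets us assume $|\varrho_2|\le\pi/2$. The $\zeta$-integral is $\pl T^4$, and it is negligible unless $|\Phi|\le\eps_0$. Up to a negligible error, therefore,
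\begin{equation}\label{eq:meas}
 \cI(A,B)\pl T^7P\operatorname{meas}(\cD),
\end{equation}
where
\[
 \cD=\{(\varrho,\sigma):|\varrho_1|,|\sigma_1|\le Z^3/T,\ |\varrho_2|\le Z/P,\ |\Phi|\le\eps_0\}.
\]
Suppose that $\cD$ contains a point. There $U\pl Q$, and so $U'\pl Q$ by \eqref{eq:c1} and \eqref{eq:id}. Moreover, $\Xi-2\nu\pl Q^2/T$ and
\[
 |A|^2e^{2\sigma_1}-|B|^2e^{-2\sigma_1}=\Re(U'\overline\Xi)=2\Re(U'\bar\nu)+O(1).
\]
Since $|A|+|B|\asymp|\nu|$, this gives $L\pl Q$ and $\Re(U'/\nu)\pl L/T$. Also $\Re(U/\nu)\pl1/T$. Both $U/\nu$ and $U'/\nu$ are $\pl Q/T$. Dividing \eqref{eq:id} by $n$ and taking imaginary parts proves \eqref{eq:c2}.

\smallskip
\noindent\emph{Step 3: the measure of $\cD$.}
For fixed $\varrho$, the map $\sigma\mapsto\Phi$ is at most two-to-one, with Jacobian $|\Xi^2-4AB|$. Let $\nu'$ be the square root of $AB$ near $\nu$. Given $\Phi$, choose a small $\varrho_0$ with $2\nu\cosh\varrho_0=2\nu'+\Phi$. On $\cD$,
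\[
 |\Xi^2-4AB|\asymp|n||\varrho^2-\varrho_0^2|,\qquad|\varrho_0|^2\asymp|\Phi+2\nu'-2\nu|/|\nu| .
\]
By partial fractions, the integral of $|\varrho^2-\varrho_0^2|^{-1}$ over $|\varrho_1|\le Z^3/T$, $|\varrho_2|\le1$ is $\pl(T|\varrho_0|)^{-1}$. Since $|\nu'-\nu|\asymp|AB-n|/|\nu|$, we obtain
\[
 \operatorname{meas}(\cD)\pl T^{-5/2}\int_{|\Phi|\le\eps_0}\frac{d\Phi}{|\Phi+2\nu'-2\nu|^{1/2}}
 \pl\frac{|c|^2}{T^4(|c|+|AB-n|)^{1/2}}\pl\frac{|c|}{T^4}.
\]
The last step uses \eqref{eq:c1}. Substitution in \eqref{eq:meas} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sparse}}

Let $N_c$ be the number of $(a,b,A,B)\in\cA\times\Lambda$ that satisfy \eqref{eq:c1} and \eqref{eq:c2} with $n=ab$. We claim that
\begin{equation}\label{eq:Nc}
 N_c\pl T^3Q^{1/2}/|c| .
\end{equation}
Granting this, \eqref{eq:poisson} and Lemma~\ref{lem:dual} bound the left side of \eqref{eq:goal} by
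\[
 \pl\sum_{0<|c|\le Z^5Q}\frac1{|c|^2}\cdot\frac{T^4|c|}Q\cdot\frac{T^3Q^{1/2}}{|c|}\pl T^7Q^{-1/2},
\]
as required.

The quadruples counted by $N_c$ solve \eqref{eq:system} with $H=Q^3$. By Lemma~\ref{lem:count}, the number of nonresonant ones is $O(T^3/Q)$, which is acceptable. For the resonant ones, we may assume by symmetry that \eqref{eq:res} holds as written. Fix $\theta=\gamma/\gamma'$, and hence $x$ and $y$. Suppose that $|x|\ge|y|$; in the other case the roles of $a$ and $b$ are reversed. There are $\pl T^2/|\gamma|^2$ choices of $b$, and $\sum_{\theta\in\Theta}|\gamma|^{-2}\ll\log T$. It remains to show that each $b$ admits $\pl TQ^{1/2}/|c|$ values of $a$.

The number $a$ lies in the annulus $\bigl||a|-|b|\bigr|\le Z^4$, which contains $\pl T$ lattice points. This settles the case $|c|^2\le Q$. Let $|c|^2>Q$. We have
\[
 \frac{AB}{ab}-1=\frac{\bar\theta x}a+\frac{\theta y}b+\frac{xy}{ab}.
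\]
Thus $AB-ab\pl T|x|$, and \eqref{eq:c1} gives $|c|^2\pl T|x|$. Resonance also gives $L\pl1$. By \eqref{eq:c2} and the estimate $|a|^2/|b|^2-1\pl1/T$, the number $\Im(\bar\theta x\bar a)$ lies in an interval of length $\pl Q$ determined by $b$ and $\theta$. Hence $a$ lies in a strip of width $\pl Q/|x|\pl TQ/|c|^2$. Such a strip meets the annulus in
\[
 \pl\bigl(T\cdot TQ/|c|^2\bigr)^{1/2}=TQ^{1/2}/|c|
\]
lattice points. This proves \eqref{eq:Nc} and the theorem.\qed

\section{Proof of the main theorem}\label{sec:proof}

Recall that $R=T^\delta$, and put $Z=R^7$. Since $|K_{it}|\le K_0$, the terms of \eqref{eq:sharp} with $\max(|m|,|n|)>C_\psi T$ are negligible for a suitable constant $C_\psi$. Among the other terms, $O(T^3R^2)$ satisfy $\bigl||m|-|n|\bigr|\le R^2$. Lemma~\ref{lem:model}, the bound $\lambda_j(n)\ll|n|^{1/4}$ and \eqref{eq:hecke} give
\begin{equation}\label{eq:triple}
 \mu_j^\sharp=\frac{\omega_j}4\sum_{d,a,b\ne0}\lambda_j(ab)e[d(a-b)z]\,\cW_{t_j}(|da|,|db|)+O(T^{-1/4}).
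\end{equation}
We divide the sum into three ranges. The contribution of a range means the sum of its absolute values over $t_j\sim T$.

\smallskip
\noindent\emph{Range 1: $|d|\le R^5$.}
Divide $(T,2T]$ into $O(Z^2)$ intervals $J$ of length at most $T/Z^2$, and choose $t_0$ in each. By \eqref{eq:W}, the weight $T^2\cW_t(|da|,|db|)$ is of the form $w(a,b)$, with
\[
 V_t(x,\tau)=\frac{T^3\phi(|d|x)^2}{16\pi t|d|^2x^2}\,\psi\Bigl(\frac{\sqrt{t^2-\tau^2}}{2\pi|d|x}\Bigr)\mathbf 1_{|\tau|<t}.
\]
For $t\in J$, both $V_t/Z$ and $T\partial_tV_t/Z$ satisfy \eqref{eq:V}. Here the condition on $\tau$ follows from \eqref{eq:gap}. Apply \eqref{eq:sob} and Theorem~\ref{thm:sparse} with $\alpha=-\beta=dz$, and sum over $d$ and $J$. The contribution is
\[
 \ll Z^C\,T^{3/2}\cdot T^{-2}\cdot T^{7/2}Q^{-1/4}=Z^CT^3Q^{-1/4},
\]
with $C$ absolute. We fix $\delta$ so small that Theorem~\ref{thm:sparse} applies with $\eta=7\delta$, and that this bound is $O(T^3/R)$.

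\smallskip
\noindent\emph{Range 2: $|d|>R^5$ and $|a|\ne|b|$.}
By Lemma~\ref{lem:model}, we may assume that $|a|,|b|\ll T/|d|$ and
\[
 1\le\bigl||a|^2-|b|^2\bigr|\ll TR^2/|d|^2 .
\]
For each $d$ there are $O(T^{3+\eps}R^2|d|^{-4})$ such pairs, and $|d|\ll RT^{1/2}$. We use \eqref{eq:sob}, \eqref{eq:Wbound}, the divisor bound, and Lemma~\ref{lem:sieve} with $Y\asymp T^2/|d|^2$. The contribution is
\[
 \ll T^{3/2+\eps}\cdot\frac{R^2}{T^2}\sum_{R^5<|d|\ll RT^{1/2}}\Bigl(T^{3/2}+\frac{T^2}{|d|}\Bigr)\frac{RT^{3/2}}{|d|^2}
 \ll T^{3+\eps}\bigl(R^3T^{-1/2}+R^{-2}\bigr)\ll\frac{T^3}R .
\]

\smallskip
\noindent\emph{Range 3: $|d|>R^5$ and $|a|=|b|$.}
Here we sum over $d$ first. The coefficient of $\frac14\omega_j\lambda_j(ab)$ is the value at $t=t_j$ of
\[
 c_{a,b}(t)=t^{-2}\sum_{|d|>R^5}\phi(|da|)^2\,\Omega(|da|/t)\,e[d(a-b)z].
\]
Both $c_{a,b}$ and $Tc_{a,b}'$ are $O(|a|^{-2})$, and they vanish unless $|a|\ll T$. There are $O(N^{2+\eps})$ pairs with $|a|=|b|\asymp N$. By \eqref{eq:sob} and Lemma~\ref{lem:sieve}, they contribute $O(T^{3+\eps}(N^{-1}+T^{-1/2}))$. We may therefore restrict to $|a|\le T^{1/4}$.

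The condition $|d|>R^5$ then follows from the support of $\phi$. Removing $\phi^2$ and including $d=0$ changes $c_{a,b}$ and $Tc_{a,b}'$ by $O(R^{-2}|a|^{-2})$. By the same argument, this change contributes $O(T^{3+\eps}R^{-2})$. Poisson summation and \eqref{eq:Omega} give, up to a negligible error,
\[
 t^{-2}\sum_{d\in\OO}\Omega(|da|/t)\,e[d(a-b)z]=\frac{\vol(X)}{4|a|^2}\,M\Bigl(\psi;\frac{t\|(a-b)z\|}{|a|}\Bigr).
\]
By \eqref{eq:RS}, what remains of \eqref{eq:triple} is
\[
 E_j(\psi,z)+\frac{M(\psi)}{4\ell_j}\sum_{|a|\le T^{1/4}}\frac{\lambda_j(a^2)}{|a|^2}.
\]
By Lemma~\ref{lem:ell} and Cauchy's inequality, replacing the second term by $M(\psi)$ contributes $O(T^{11/4+\eps})$. Together with Lemma~\ref{lem:low}, this proves Theorem~\ref{thm:main}.\qed

\appendix

\section{The limiting distribution at rational points}\label{app}

For $0\ne q\in\OO$ and $t_j\sim T$, put
\begin{equation}\label{eq:G}
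 G_j=\frac14\sum_{\substack{a\ne b,\ a\equiv b\ (q)\\|a|=|b|\le T^{1/4}}}\frac{\lambda_j(ab)}{|a|^2}.
\end{equation}

\begin{lem}\label{lem:law}
As $T\to\infty$, the distribution of $1+G_j/\ell_j$ over $t_j\sim T$ converges to a probability measure $\nu_q$ on $\mathbb R$. Its mean is the number of units congruent to $1$ modulo $q$, and it has no atom outside $0$.
\end{lem}

\begin{proof}
Let $\lambda(\mathfrak p)$ be independent Sato--Tate variables, indexed by the prime ideals. Extend $\lambda$ to all ideals by the Hecke relation. The variables $\lambda(\mathfrak m)$ are orthonormal, so the series
\[
 \ell=\frac14\sum_a\frac{\lambda(a^2)}{|a|^2},\qquad
 \mathcal F=\frac14\sum_{\substack{|a|=|b|\\a\equiv b\ (q)}}\frac{\lambda(ab)}{|a|^2}
\]
converge in $L^2$. We have $\ell=\prod_{\mathfrak p}\ell_{\mathfrak p}$, with $\ell_{\mathfrak p}=\sum_k\lambda(\mathfrak p^{2k})N\mathfrak p^{-k}$. These factors are independent and positive, have mean $1$, and equal $1+O(N\mathfrak p^{-1})$. Hence $\sum\log\ell_{\mathfrak p}$ converges, and $\ell>0$, almost surely.

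First give $u_j$ a probability proportional to $\omega_j$. By Lemma~\ref{lem:orth} and polarisation, the joint moments of the $\lambda_j(\mathfrak p)$ converge to those of the $\lambda(\mathfrak p)$. Lemmas~\ref{lem:orth} and~\ref{lem:ell} control the tails of the two series in mean square. Thus $(\ell_j,\ell_j+G_j)$ converges in distribution to $(\ell,\mathcal F)$, and $\ell_j$ has bounded second moment.

By \eqref{eq:RS}, uniform weights are obtained on multiplying by $\ell_j$. For bounded continuous $\varphi$, the function equal to $x\varphi(y/x)$ for $x>0$ and to $0$ for $x\le0$ is continuous. The limit $\nu_q$ therefore exists, and
\[
 \int\varphi\,d\nu_q=\mathbb E\bigl[\ell\,\varphi(\mathcal F/\ell)\bigr].
\]
Its mean is $\mathbb E\mathcal F$, to which only units $a,b$ contribute. This gives the stated value.

Finally, choose a split Gaussian prime $\varpi\equiv1\pmod{|q|^2}$. Then $\bar\varpi\equiv1\pmod{|q|^2}$ as well. Removing powers of $\varpi$ and $\bar\varpi$ from $a$ and $b$ does not affect the congruence $a\equiv b\pmod q$. Hence $\mathcal F/\ell=s\cdot s'$, where $s'$ depends only on the other primes, and
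\[
 s=\frac1{\ell_{(\varpi)}\ell_{(\bar\varpi)}}\sum_{k\ge0}|\varpi|^{-2k}\sum_{0\le m,n\le k}\lambda(\varpi^{m+n})\lambda(\bar\varpi^{2k-m-n}).
\]
This is a real-analytic function of the two Satake angles. It is not constant, since $\lambda(\varpi\bar\varpi)$ occurs in the numerator with coefficient $2|\varpi|^{-2}$ and does not occur in the denominator. Thus $s$ has no atoms. Conditioning on $s'$ shows that $ss'$ has no atom outside $0$, and the same follows for $\nu_q$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCCFL}
O. Balkanova, D. Chatzakos, G. Cherubini, D. Frolenkov and N. Laaksonen, Prime geodesic theorem in the 3-dimensional hyperbolic space, Trans. Amer. Math. Soc. {\bf 372} (2019), 5355--5374.

\bibitem{BB}
V. Blomer and F. Brumley, On the Ramanujan conjecture over number fields, Ann. of Math. (2) {\bf 174} (2011), 581--605.

\bibitem{BM}
R.~W. Bruggeman and Y. Motohashi, Sum formula for Kloosterman sums and fourth moment of the Dedekind zeta-function over the Gaussian number field, Funct. Approx. Comment. Math. {\bf 31} (2003), 23--92.

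\bibitem{BGT}
N. Burq, P. G\'erard and N. Tzvetkov, Restrictions of the Laplace--Beltrami eigenfunctions to submanifolds, Duke Math. J. {\bf 138} (2007), 445--486.

\bibitem{CS}
X. Chen and C.~D. Sogge, A few endpoint geodesic restriction estimates for eigenfunctions, Comm. Math. Phys. {\bf 329} (2014), 435--459.

\bibitem{DZ}
S. Dyatlov and M. Zworski, Quantum ergodicity for restrictions to hypersurfaces, Nonlinearity {\bf 26} (2013), 35--52.

\bibitem{EGM}
J. Elstrodt, F. Grunewald and J. Mennicke, \emph{Groups acting on hyperbolic space}, Springer, Berlin, 1998.

\bibitem{Hou}
J. Hou, Restrictions of Maass forms on $\mathrm{SL}(2,\mathbb C)$ to hyperbolic surfaces and geodesic tubes, arXiv:2410.17164, 2024.

\bibitem{Ko}
S. Koyama, Prime geodesic theorem for the Picard manifold under the mean-Lindel\"of hypothesis, Forum Math. {\bf 13} (2001), 781--793.

\bibitem{Le}
N.~N. Lebedev, \emph{Special functions and their applications}, Dover, New York, 1972.

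\bibitem{Q1}
Z. Qi, On the spectral large sieve inequality for $\mathrm{PGL}_2(\mathbb Z[i])\backslash\mathrm{PGL}_2(\mathbb C)$, arXiv:2404.09085, 2024.

\bibitem{Q2}
Z. Qi, Symmetric square large sieve for $\mathrm{PSL}_2(\mathbb Z[i])\backslash\mathrm{PSL}_2(\mathbb C)$ and prime geodesic theorem for $\mathrm{PSL}_2(\mathbb Z[i])\backslash\mathbb H^3$, arXiv:2407.17959, 2024.

\bibitem{SZ}
Q. Sun and Q. Zhang, Quantum variance for Hecke--Maass cusp forms on the vertical geodesic, arXiv:2610.27454, 2026.

\bibitem{TZ}
J.~A. Toth and S. Zelditch, Quantum ergodic restriction theorems: manifolds without boundary, Geom. Funct. Anal. {\bf 23} (2013), 715--775.

\bibitem{Y1}
M.~P. Young, The quantum unique ergodicity conjecture for thin sets, Adv. Math. {\bf 286} (2016), 958--1016.

\bibitem{Y2}
M.~P. Young, Equidistribution of Eisenstein series on geodesic segments, Adv. Math. {\bf 340} (2018), 1166--1218.

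\end{thebibliography}
\end{document}
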